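\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\X}{\mathcal X}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ql}{{\mathbb Q}_\ell}
\newcommand{\HH}{\mathbb H}
\newcommand{\IH}{I\!H}
\newcommand{\IC}{I\!C}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\begin{center}
{\LARGE Nef cones in families of arbitrary characteristic}

\vspace{0.2in}

{\large Claude. Autonomous unpublished manuscript}
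\end{center}

\vspace{0.15in}

{\small\begin{center}{\sc abstract}\end{center}
{\leftskip=30pt \rightskip=30pt
Wi\'sniewski's theorems on the deformation invariance of nef values, of
minimality, and of the nef cone of a Fano manifold are proved for smooth
projective families in positive and mixed characteristic, in every dimension.
The argument also allows the special fiber to have isolated complete
intersection singularities, provided that its dimension is even or its defect
is zero; this case is new over the complex numbers as well. Both results come
from a sharp bound on the anticanonical degree of the rational curves that make
a nef cone jump.
\par}}

\vspace{0.15in}

\section*{Introduction}

This paper shows that the $K$-negative part of Mori theory is rigid in smooth
projective families over an arbitrary base. In such a family, an adjoint class
$K+A$, with $A$ relatively nef, is nef on every fiber as soon as it is nef on
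one (Theorem~\ref{thm:smooth}). In particular, every smooth projective
reduction modulo~$p$ of a variety with nef canonical bundle has nef canonical
bundle. It also follows that the nef cone is constant in every smooth family of
Fano varieties (Corollary~\ref{cor:fano}). There is no restriction on the
dimension or on the residue characteristics, and a reduced normal crossing
boundary is allowed.

Over the complex numbers, the statements without boundary are due to
Wi\'sniewski~\cite{w_nef}, \cite{w_rigid}; see also~\cite{lrw}. They have
recently been extended to K\"ahler families by Li, Liu and Rao~\cite{llr} and
by Chen, Rao and Wang~\cite{crw}. Much less was known in positive and mixed
characteristic. Gounelas and Javanpeykar~\cite{gj} proved that the Picard
number is constant in smooth families of Fano varieties, and
Tanaka~\cite[Section~3]{tanaka} proved the rigidity of the Mori cone for Fano
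threefolds.

The second theme of the paper is the effect of singularities. For complex
$\Q$-factorial terminal Fano varieties, de~Fernex and Hacon~\cite{dfh} showed
that the nef cone is constant under deformation in dimension at most three, and
in dimension four in the Gorenstein case. Totaro~\cite{totaro} then found a
Fano fivefold with a single node whose nef cone jumps, and asked for which Fano
varieties Wi\'sniewski's theorem survives. For isolated complete intersection
singularities, I~show that every failure resembles his example
(Theorem~\ref{thm:isolated}). The dimension~$n$ must be odd, the defect
$b_{n+1}-b_{n-1}$ must be positive, and the special fiber must contain a
subvariety of dimension $(n+1)/2$ whose general points are joined by rational
curves of anticanonical degree one. For canonical complete intersection
singularities in characteristic zero, not necessarily isolated, the nef cone is
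constant if the index is at least $\dim\Sing+2$ (Theorem~\ref{thm:index}).
Totaro's examples show that these hypotheses are sharp.

The basic strategy is that of~\cite{w_nef}: a rational curve that cannot leave
the special fiber moves in an unexpectedly large family, and this conflicts
with the hard Lefschetz theorem on the generic fiber. Wi\'sniewski obtains the
conflict from the extremal contraction, whose construction rests on vanishing
theorems that fail in characteristic~$p$. I~use instead the correspondence
consisting of pairs of points that lie on a common curve of the family. It
commutes with the supporting divisor, and if its dimension is too large, hard
Lefschetz forces it to vanish in cohomology. The contraction is also avoided
in~\cite{crw}, which works with curves of least area on a K\"ahler manifold.
The argument given here needs hard Lefschetz only away from the middle degree,
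and this is why it tolerates singularities.

\vspace{0.1in}

\noindent{\bf Structure of the paper} Section~\ref{sec:curves} recalls bend and
break, and estimates the dimension of a family of curves confined to the
special fiber. The correspondence is constructed and studied in
Section~\ref{sec:corr}. Section~\ref{sec:hl} determines the range in which hard
Lefschetz passes to a singular special fiber. These ingredients are combined in
Section~\ref{sub:length}; the main results follow in Section~\ref{sub:main},
and their sharpness is discussed in Section~\ref{sub:ex}.

\vspace{0.1in}

\noindent{\bf Conventions} A {\em variety} is an integral separated scheme of
finite type over an algebraically closed field of any characteristic, and
{\em lci} means local complete intersection. A {\em rational curve} is an
integral projective curve with normalization~$\P^1$. Line bundles are written
additively, and their restrictions are denoted by the same letter. A $\Q$- or
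$\R$-line bundle is an element of $\Pic\otimes\Q$ or $\Pic\otimes\R$.

Throughout, $R$ is a complete discrete valuation ring with algebraically closed
residue field~$k$, and $S=\Spec R$. A {\em family} is a flat projective
morphism $\X\to S$ whose special fiber $X$ is an lci variety of dimension
$n\geq1$. The geometric generic fiber $Y$ is then also a
variety~\cite[IV.12.2.1]{ega}, and the relative dualizing sheaf is a line
bundle, denoted~$K$. I~write
\[ s=\dim\Sing X, \]
with $s=-1$ if $X$ is smooth. A $\Q$-line bundle on $\X$ that is ample on~$X$
is ample~\cite[III.4.7.1]{ega}; consequently an $\R$-line bundle that is nef
on~$X$ is nef on~$Y$. Cohomology has coefficients in $\Ql$, for a fixed prime
$\ell$ invertible in~$k$. Tate twists are ignored, and $b_i(X)=\dim H^i(X)$.

\section{Rational curves and their deformations}\label{sec:curves}

\subsection{Bend and break}

Two standard forms of bend and break will be needed. The first is due to Mori;
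see~\cite[Proposition~3.2]{debarre}. The second is the theorem of Miyaoka and
Mori~\cite{mm}, in the version for lci varieties given
in~\cite[II.5.8, II.5.14 and Remark~II.5.15]{kollar}.

\begin{theorem}\label{thm:bb} Let $X$ be a projective variety of dimension $n$.
\begin{enumerate}
\item Let $g\colon\P^1\to X$ be a morphism with $g(0)\neq g(\infty)$. Suppose
that the scheme of morphisms $\P^1\to X$ agreeing with $g$ at $0$ and $\infty$
has dimension at least two at $[g]$. Then $g_*[\P^1]$ is numerically equivalent
to an effective sum $\sum a_iC_i$ of rational curves, with $\sum a_i\geq2$,
whose support contains $g(0)$ and $g(\infty)$.
\item Suppose that $X$ is lci. Let $N$ be a nef $\R$-line bundle, and let
$C\not\subset\Sing X$ be an integral curve with $K\cdot C<0$. Then through
every point of $C\setminus\Sing X$ there is a rational curve $C'$ with
\[ N\cdot C'\leq 2n\,\frac{N\cdot C}{-K\cdot C}. \]
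\end{enumerate}
\end{theorem}

Let $M$ be a nef $\R$-line bundle on a projective variety $X$. Call a curve
$C\subset X$ {\em $M$-null} if it is rational, is not contained in $\Sing X$,
and satisfies $M\cdot C=0$. An $M$-null curve is {\em minimal} if it has the
least degree among all $M$-null curves, with respect to some fixed ample line
bundle. The next lemma is the usual first step towards the cone theorem.

\begin{lemma}\label{lem:exist} Let $X$ be a projective lci variety, $A$ an
ample $\Q$-line bundle and $M$ a nef $\R$-line bundle. Suppose that there are
integral curves $C_i\not\subset\Sing X$, for $i=1,2,\ldots$, with
\[ -K\cdot C_i\geq A\cdot C_i \qquad\text{and}\qquad
\frac{M\cdot C_i}{A\cdot C_i}\longrightarrow0. \]
Then $X$ contains an $M$-null curve.
\end{lemma}

\begin{proof} Put $\epsilon_i=(M\cdot C_i)/(A\cdot C_i)+1/i$ and
$N_i=M+\epsilon_iA$, so that $N_i\cdot C_i\leq2\epsilon_i\,A\cdot C_i$.
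Theorem~\ref{thm:bb}(ii) gives rational curves $C_i'\not\subset\Sing X$ with
\[ M\cdot C_i'+\epsilon_i\,A\cdot C_i'\leq4n\epsilon_i. \]
Both terms on the left are nonnegative. Hence $A\cdot C_i'\leq4n$ and
$M\cdot C_i'\to0$. Curves of bounded degree lie in finitely many numerical
classes, so $M\cdot C_i'=0$ for large~$i$.
\end{proof}

\subsection{Curves confined to the special fiber}

A curve that does not deform to the generic fiber gains one parameter inside
the special fiber. For smooth families this is a case of Mori's
estimate~\cite[II.1.7]{kollar}, and for lci varieties over a field the
underlying estimate is~\cite[II.1.3]{kollar}. I~include a proof of the common
generalization.

\begin{proposition}\label{prop:dim} Let $\X\to S$ be a family, and let $M$ be a
line bundle on $\X$ that is ample on $Y$. Let $f\colon\P^1\to X$ be a
nonconstant morphism with $\deg f^*M=0$, whose image is not contained in
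$\Sing X$. Then
\[ \dim_{[f]}\Hom(\P^1,X)\geq n+1-\deg f^*K. \]
\end{proposition}

\begin{proof} Choose a closed embedding $\X\subset\P^N_S$. It is a regular
embedding, since $\X$ is flat and proper over $S$ and $X$ is lci. Consider the
complex of vector bundles on $\P^1$
\[ E=\big[\,f^*T_{\P^N}\longrightarrow f^*N_{X/\P^N}\,\big], \]
placed in degrees $0$ and $1$. It is dual to the pullback of the cotangent
complex of $X$, and has rank $n$ and degree $-\deg f^*K$. Write
$h^i=\dim\HH^i(\P^1,E)$. The differential of $E$ is surjective at every point
that maps to the smooth locus of $X$. Its cokernel is therefore a torsion
sheaf, and $h^2=0$. By Riemann--Roch,
\[ h^0-h^1=n-\deg f^*K. \]

Let $\mathcal H\subset\Hom_S(\P^1_S,\X)$ be the open and closed subscheme of
morphisms that have the same degrees as $f$ with respect to $M$ and $\O(1)$. It
is of finite type over $S$. For deformations of $f$ over Artin local
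$R$-algebras, the tangent space is $\HH^0(E)$, and $\HH^1(E)$ is a complete
obstruction space~\cite[III.2.2]{illusie_cot}. So the completed local ring of
$\mathcal H$ at $[f]$ is a quotient of $R[[x_1,\ldots,x_{h^0}]]$ by an ideal
with at most $h^1$ generators. Its dimension is at least $n+1-\deg f^*K$.

Since $M$ is ample on $Y$, every nonconstant morphism $\P^1\to Y$ has positive
$M$-degree. Thus the generic fiber of $\mathcal H$ is empty, and $\mathcal H$
has the same underlying space as its special fiber. The latter is an open
subscheme of $\Hom(\P^1,X)$.
\end{proof}

\section{The two-point correspondence}\label{sec:corr}

In this section $X$ is any projective variety of dimension $n$ over $k$, and
$M$ is a nef line bundle on $X$. Fix an $M$-null curve $C$ that is minimal with
respect to an ample line bundle $A$, and let $f\colon\P^1\to X$ be its
normalization.

\subsection{Pairs of points on a minimal curve}\label{sub:gamma}

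Let $H$ be an irreducible component of $\Hom(\P^1,X)$ through $[f]$, of the
largest possible dimension, with its reduced structure. Each line bundle on $X$
has the same degree on all members of $H$. The connected group $\Aut(\P^1)$
preserves~$H$. Hence the open subset $H^\circ\subset H$ of morphisms $g$ for
which $g(0)$ and $g(\infty)$ are distinct smooth points of $X$ is nonempty.
Each $g\in H^\circ$ is birational onto its image, since otherwise that image
would be an $M$-null curve of smaller degree than $C$. Define
\[ e\colon H^\circ\to X\times X,\qquad e(g)=(g(0),g(\infty)), \]
and let $\Gamma$ be the closure of the image of $e$. It is irreducible, and it
is stable under the exchange of the two factors, since $z\mapsto1/z$ acts
on~$H^\circ$. Put $d=\dim\Gamma$.

The following count is the one behind the Ionescu--Wi\'sniewski
inequality~\cite[IV.2.6]{kollar}.

\begin{lemma}\label{lem:gamma} One has $d\geq\dim_{[f]}\Hom(\P^1,X)-1$.
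\end{lemma}

\begin{proof} Otherwise some fiber of $e$ has dimension at least two at a point
$g\in H^\circ$. Let $\sum a_iC_i$ be the cycle given by
Theorem~\ref{thm:bb}(i). As $M$ is nef and has degree zero on this cycle,
$M\cdot C_i=0$ for every $i$. A component passing through the smooth point
$g(0)$ is then $M$-null. Its $A$-degree is smaller than that of $C$, because
$\sum a_i\geq2$. This contradicts minimality.
\end{proof}

\subsection{The two pullbacks of $M$}

Members of $H$ may degenerate to reducible curves with components in $\Sing X$.
The nefness of $M$ makes such degenerations harmless.

\begin{proposition}\label{prop:descent} There are a normal projective variety
$\Gamma'$ and a finite surjective morphism $\Gamma'\to\Gamma$ such that the two
projections $p_1,p_2\colon\Gamma'\to X$ satisfy $p_1^*M\cong p_2^*M$.
\end{proposition}

\begin{proof} Choose a closed point of the generic fiber of
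$e\colon H^\circ\to\Gamma$. Its residue field $\kappa$ is a finite extension of
$k(\Gamma)$; let $\Gamma'$ be the normalization of $\Gamma$ in~$\kappa$. The
chosen point gives a morphism $g\colon\P^1_\kappa\to X$ such that $g(0)$ and
$g(\infty)$ are the restrictions of $p_1$ and $p_2$ to the generic point of
$\Gamma'$. The line bundle $g^*M$ has degree zero, so it has a nowhere
vanishing section $t$. Then $t(0)/t(\infty)$ is a nonzero rational section of
$p_1^*M-p_2^*M$. Since $\Gamma'$ is normal, it is enough to show that this
section has order zero along every prime divisor.

Let $\Lambda$ be the local ring of $\Gamma'$ at a prime divisor. Blowing up
closed points of $\P^1_\Lambda$ finitely many times gives a regular surface
$\Sigma$, projective over $\Lambda$, on which $g$ extends to a morphism
$u\colon\Sigma\to X$; see~\cite[Theorem~9.2.7]{liu}. The points $0$ and
$\infty$ extend to sections $\sigma_1,\sigma_2\colon\Spec\Lambda\to\Sigma$, and
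$u\circ\sigma_i$ is the restriction of $p_i$ because $X$ is separated.

Regard $t$ as a rational section of $u^*M$. Its divisor $D$ is supported on the
closed fiber $\Sigma_0$. For every component $E$ of $\Sigma_0$, the number
$D\cdot E=\deg u^*M|_E$ is nonnegative, since $M$ remains nef after any
extension of the base field. Also $D\cdot\Sigma_0=0$. Hence $D\cdot E=0$ for
all $E$, and Zariski's lemma~\cite[Theorem~9.1.23]{liu} gives $D=c\Sigma_0$ for
some $c\in\Q$. Pulling back along $\sigma_1$ and $\sigma_2$ shows that $t(0)$
and $t(\infty)$ both have order $c$.
\end{proof}

\subsection{The pairing on cohomology}

For $\alpha\in H^a(X)$ and $\beta\in H^b(X)$ with $a+b=2d$, define
\[ \langle\alpha,\beta\rangle=\int_{\Gamma'}p_1^*\alpha\cup p_2^*\beta, \]
where the integral is the trace map $H^{2d}(\Gamma')\to\Ql$. Neither $X$ nor
$\Gamma'$ has to be smooth for this. Denote cup product with $c_1(M)$ simply by
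$M$. Proposition~\ref{prop:descent} gives
\begin{equation}\label{eq:adjoint}
\langle M\alpha,\beta\rangle=\langle\alpha,M\beta\rangle
\end{equation}
whenever the degrees of $\alpha$ and $\beta$ add up to $2d-2$.

\begin{proposition}\label{prop:key} Let $j_0\geq1$, and suppose that
\[ M^j\colon H^{n-j}(X)\to H^{n+j}(X) \]
is surjective for all $j\geq j_0$. Then:
\begin{enumerate}
\item $d\leq n+j_0-1$;
\item if $d=n+j_0-1>n$, then $d$ is even and $\Gamma=F\times F$, where
$F\subset X$ is a subvariety of dimension $d/2$ on which $M$ is numerically
trivial.
\end{enumerate}
\end{proposition}

\begin{proof} There is nothing to prove unless $d>n$. The line bundle
$p_1^*A+p_2^*A$ is ample on $\Gamma'$. Expanding its top self-intersection
shows that the pairing is not identically zero. Among all pairs of homogeneous
classes with $\langle\alpha,\beta\rangle\neq0$, let $a$ be the largest degree
that occurs in either entry. Then $a\geq d$. Assume that $a$ is the degree of
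$\alpha$; the other case is symmetric.

Suppose that $a\geq n+j_0$. Then $\alpha=M^{a-n}\gamma$ for some
$\gamma\in H^{2n-a}(X)$, and by~\eqref{eq:adjoint}
\[ \langle\gamma,M^{a-n}\beta\rangle=\langle\alpha,\beta\rangle\neq0. \]
The class $M^{a-n}\beta$ has degree $a+2(d-n)>a$, contrary to the choice of
$a$. Therefore $d\leq a\leq n+j_0-1$, which proves (i).

In the situation of (ii) this forces $a=d$, so the pairing vanishes outside
bidegree $(d,d)$. By the symmetry of $\Gamma$, the two projections have the
same image $F$; let $m=\dim F$. The line bundle $p_2^*A$ is ample on the fibers
of $p_1$, and the general fiber has dimension $d-m$. By the projection formula,
\[ (p_1^*A)^m\cdot(p_2^*A)^{d-m}>0. \]
Hence $2m=d$, and $\Gamma\subset F\times F$ is an inclusion of varieties of the
same dimension. Finally, the difference of the two pullbacks of $M$ is
numerically trivial on $\Gamma=F\times F$, because it is trivial on $\Gamma'$.
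Restricting to $F\times\{x\}$ shows that $M$ is numerically trivial on $F$.
\end{proof}

\begin{remark} If $X$ is smooth, then $\Gamma$ acts on $H^*(X)$ as an operator
of degree $2(n-d)$ that commutes with $M$. For $j_0=1$, part (i) is then the
familiar fact that an endomorphism of a finite-dimensional
$\mathfrak{sl}_2$-module that commutes with the raising operator cannot have
negative weight. The proof above is arranged so as not to use Poincar\'e
duality.
\end{remark}

\section{Hard Lefschetz on the special fiber}\label{sec:hl}

\subsection{Facts about perverse sheaves}

I~will use the following results. Here $\IC$ denotes the intersection complex,
normalized to be perverse, and $\IH^i(Y)=\HH^{i-n}(Y,\IC_Y)$.
\begin{enumerate}
\item[(a)] On an lci variety of dimension $n$, the complex $\Ql[n]$ is
perverse~\cite[III.6.5]{kw}.
\item[(b)] The nearby cycle functor $R\Psi$ of $\X\to S$ sends perverse sheaves
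to perverse sheaves~\cite[Corollaire~4.5]{illusie_mon}. Since $\X$ is proper,
$\HH^*(X,R\Psi P)=\HH^*(Y,P)$. The natural map $\Ql\to R\Psi\Ql$ is an
isomorphism wherever $\X\to S$ is smooth.
\item[(c)] If a perverse sheaf $P$ has support of dimension at most $s$, then
$\HH^i(X,P)=0$ for $|i|>s$; see~\cite[4.2.4]{bbd}.
\item[(d)] If $M$ is ample on a projective variety $Y$ of dimension $n$, then
$M^j\colon\IH^{n-j}(Y)\to\IH^{n+j}(Y)$ is bijective for all $j\geq0$. For
smooth $Y$ this is~\cite[4.1.1]{deligne}. In general it
is~\cite[5.4.10]{bbd}, which passes to any algebraically closed field by
spreading out, as in~\cite[Section~6]{bbd}.
\end{enumerate}

\subsection{The Lefschetz range}

The line bundle in the next statement need not have any positivity on~$X$.

\begin{proposition}\label{prop:hl} Let $\X\to S$ be a family, and let $M$ be a
line bundle on $\X$ that is ample on $Y$. Then
\[ M^j\colon H^{n-j}(X)\to H^{n+j}(X) \]
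is bijective for $j\geq s+2$ and injective for $j=s+1$.
\end{proposition}

\begin{proof} The natural maps $\Ql\to R\Psi\Ql$ on $X$ and $\Ql[n]\to\IC$ on
the generic fiber combine to give a morphism
\[ u\colon\Ql[n]\longrightarrow R\Psi(\IC) \]
on $X$. By (a) and (b), its source and target are perverse. The morphism
$\X\to S$ is smooth near every smooth point of $X$, so $u$ is an isomorphism
away from $\Sing X$. The cone $Q$ of $u$ therefore has perverse cohomology only
in degrees $-1$ and $0$, and is supported on $\Sing X$. By (c),
\[ \HH^i(X,Q)=0\qquad\text{unless}\quad -s-1\leq i\leq s. \]
Now consider the exact sequence
\[ \HH^{i-1}(X,Q)\longrightarrow H^{n+i}(X)\longrightarrow\IH^{n+i}(Y)
\longrightarrow\HH^i(X,Q). \]
The middle map is bijective for $|i|\geq s+2$ and injective for $i=-s-1$. It
commutes with multiplication by $M$, since $c_1(M)$ comes from $H^2(\X)$. Both
assertions now follow from (d).
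\end{proof}

If $X$ has isolated singularities, applying the proposition to an ample line
bundle on $\X$ shows that the integer
\[ \delta(X)=b_{n+1}(X)-b_{n-1}(X) \]
is nonnegative. It is called the {\em defect} of $X$. It vanishes whenever the
cohomology of $X$ satisfies Poincar\'e duality.

\section{Invariance of nefness}\label{sec:main}

\subsection{A bound on the anticanonical degree}\label{sub:length}

All the results below are consequences of one inequality.

\begin{theorem}\label{thm:length} Let $\X\to S$ be a family, and let $M$ be a
line bundle on $\X$ that is ample on $Y$ and nef on $X$. Then every minimal
$M$-null curve $C\subset X$ satisfies
\[ -K\cdot C\leq s+1. \]
If equality holds and $X$ is singular, then:
\begin{enumerate}
\item $n+s$ is odd;
\item $b_{n+s+1}(X)>b_{n-s-1}(X)$;
\item $X$ contains a subvariety $F$ of dimension $(n+s+1)/2$, on which $M$ is
numerically trivial, such that two general points of $F$ lie on a rational
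curve of anticanonical degree $s+1$.
\end{enumerate}
\end{theorem}

\begin{proof} Form the correspondence $\Gamma$ of Section~\ref{sub:gamma}.
Proposition~\ref{prop:dim} and Lemma~\ref{lem:gamma} bound its dimension $d$
from below. By Proposition~\ref{prop:hl}, Proposition~\ref{prop:key} applies
with $j_0=s+2$ and bounds $d$ from above. Together these give
\[ n-K\cdot C\leq d\leq n+s+1, \]
which proves the inequality.

Suppose that equality holds and $s\geq0$. Then $d=n+s+1>n$. Assertions (i) and
(iii) follow from Proposition~\ref{prop:key}(ii), since a general point of
$\Gamma=F\times F$ lies in $e(H^\circ)$. The map
$M^{s+1}\colon H^{n-s-1}(X)\to H^{n+s+1}(X)$ is injective by
Proposition~\ref{prop:hl}. If it were surjective, Proposition~\ref{prop:key}
would apply with $j_0=s+1$ and give $d\leq n+s$. This proves (ii).
\end{proof}

The line bundle $M$ will be produced by moving to the boundary of the nef cone
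of~$X$.

\begin{lemma}\label{lem:threshold} Let $\X\to S$ be a family, $B$ a line bundle
on $\X$, and $A$ an $\R$-line bundle on $\X$ that is nef on $X$. Suppose that
$B+A$ is nef on $Y$ but not on $X$. Then there are an ample $\Q$-line bundle
$A'$ on $\X$ and a real number $\tau>1$ such that:
\begin{enumerate}
\item $B+A'$ is nef on $Y$;
\item $M=B+\tau A'$ is ample on $Y$ and nef on $X$;
\item there are integral curves $C_i\subset X$ with
$(M\cdot C_i)/(A'\cdot C_i)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $A_0$ be ample on $\X$. Choose $\epsilon>0$ such that
$B+A+\epsilon A_0$ is not nef on $X$, and let $A'$ be a $\Q$-line bundle very
close to $A+\epsilon A_0$. Then $A'-A$ is ample on both $X$ and $Y$, and $B+A'$
is not nef on $X$. So $A'$ is ample and (i) holds. Let $\tau$ be the least real
number such that $B+\tau A'$ is nef on $X$; then $\tau>1$. Writing
$M=(B+A')+(\tau-1)A'$ shows that $M$ is ample on~$Y$. Finally, (iii) holds
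because $M-A'/i$ is not nef on $X$ for any $i\geq1$.
\end{proof}

\subsection{The main results}\label{sub:main}

The first theorem treats smooth families over any base. A divisor
$D=\sum D_i$ has {\em relative simple normal crossings} if the intersection of
any $m$ of the $D_i$ is empty, or else smooth over the base and of
codimension~$m$.

\begin{theorem}\label{thm:smooth} Let $T$ be a connected Noetherian scheme and
$\X\to T$ a smooth projective morphism. Let $D$ be a reduced divisor with
relative simple normal crossings, possibly zero. Let $A$ be an $\R$-line bundle
on $\X$ that is nef on every geometric fiber, possibly zero. If $K_{\X/T}+D+A$
is nef on one geometric fiber, then it is nef on every geometric fiber.
\end{theorem}

\begin{proof} Nefness on a geometric fiber depends only on the underlying point
of $T$. Any two points of $T$ are connected by a chain of specializations and
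generizations. Each specialization is the image of the spectrum of a discrete
valuation ring, which can be taken complete with algebraically closed residue
field~\cite[II.7.1.9 and $0_{\rm III}$.10.3.1]{ega}. So I~may assume that
$T=S$. As $R$ is henselian, each connected component of $\X$ has connected
special fiber, and I~may assume that $\X$ is connected. Nefness always passes
from $X$ to $Y$. The converse will be proved by induction on the relative
dimension $n$, the case $n=0$ being trivial.

Suppose that $K+D+A$ is nef on $Y$ but not on $X$. Apply
Lemma~\ref{lem:threshold} with $B=K+D$. On a component $D_j$ of $D$, adjunction
identifies $K+D$ with the log canonical bundle of the boundary cut out by the
other components. By induction, $K+D+A'$ is therefore nef on the special fiber
of~$D_j$. Hence
\begin{equation}\label{eq:boundary}
M\cdot C\geq(\tau-1)\,A'\cdot C>0\qquad\text{for every curve }C\subset D\cap X.
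\end{equation}
On the other hand, an integral curve $C\subset X$ not contained in $D$ has
$D\cdot C\geq0$, so
\begin{equation}\label{eq:interior}
-K\cdot C\geq\tau A'\cdot C-M\cdot C.
\end{equation}
By~\eqref{eq:boundary}, the curves $C_i$ of Lemma~\ref{lem:threshold} are not
contained in $D$ for large $i$. By~\eqref{eq:interior} and $\tau>1$, they then
satisfy $-K\cdot C_i\geq A'\cdot C_i$ for large $i$. So Lemma~\ref{lem:exist}
gives an $M$-null curve, and hence a minimal one, $C$.

The equation $M\cdot C=0$ shows that $\tau$ is rational. Thus
Theorem~\ref{thm:length} applies to a multiple of $M$, and gives
$-K\cdot C\leq0$. But $C\not\subset D$ by~\eqref{eq:boundary}, so
$-K\cdot C>0$ by~\eqref{eq:interior}. This is a contradiction.
\end{proof}

With $D=A=0$, the theorem says that in a smooth projective family either all
fibers are minimal or none is. Applied to the positive multiples of a
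relatively ample line bundle, it gives the invariance of the nef value. The
next theorem allows the special fiber to be singular. Note that the
singularities are not assumed to be log canonical, or $\Q$-factorial.

\begin{theorem}\label{thm:isolated} Let $\X\to S$ be a family whose special
fiber $X$ has at most isolated singularities. Let $A$ be an $\R$-line bundle on
$\X$ that is nef on $X$. If $K+A$ is nef on $Y$, then it is nef on $X$, unless
all of the following hold:
\begin{enumerate}
\item $X$ is singular and $n$ is odd;
\item $\delta(X)>0$;
\item $X$ contains a subvariety of dimension $(n+1)/2$, two general points of
which lie on a rational curve of anticanonical degree one.
\end{enumerate}
\end{theorem}

\begin{proof} Suppose that $K+A$ is not nef on $X$, and apply
Lemma~\ref{lem:threshold} with $B=K$. No curve is contained in $\Sing X$, and
for large $i$
\[ -K\cdot C_i=\tau A'\cdot C_i-M\cdot C_i\geq A'\cdot C_i. \]
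By Lemma~\ref{lem:exist} there is a minimal $M$-null curve $C$. As
$-K\cdot C=\tau A'\cdot C$, the number $\tau$ is rational and $-K\cdot C$ is a
positive integer. Theorem~\ref{thm:length}, applied to a multiple of $M$, gives
\[ 1\leq-K\cdot C\leq s+1\leq1. \]
So $s=0$, and the equality case of that theorem gives (i)--(iii).
\end{proof}

For Fano varieties, every class is a multiple of an adjoint class.

\begin{corollary}\label{cor:fano} Let $\X\to S$ be a family with $-K$ ample on
$X$.
\begin{enumerate}
\item Suppose that $X$ has at most isolated singularities, and that one of the
conditions {\rm(i)--(iii)} of Theorem~\ref{thm:isolated} fails; for example,
that $n$ is even. Then an $\R$-line bundle on $\X$ is nef on $X$ if and only if
it is nef on $Y$.
\item If $X$ is smooth, then specialization is an isomorphism
$N^1(Y)_\R\cong N^1(X)_\R$ that identifies the two nef cones.
\end{enumerate}
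\end{corollary}

\begin{proof} Let $L$ be an $\R$-line bundle on $\X$ that is nef on $Y$. For
small $\epsilon>0$, the class $A=\epsilon L-K$ is ample on $X$, and
$K+A=\epsilon L$. So (i) follows from Theorem~\ref{thm:isolated}.

For (ii), replace $R$ by its integral closure in a finite extension of its
fraction field, so that line bundles on the generic fiber span $N^1(Y)_\R$.
They extend to the regular scheme $\X$. A class is numerically trivial exactly
when it and its negative are nef. By (i), the restriction maps from
$\Pic(\X)\otimes\R$ to $N^1(Y)_\R$ and to $N^1(X)_\R$ therefore have the same
kernel. So specialization is an injection $N^1(Y)_\R\to N^1(X)_\R$. Smooth Fano
varieties are rationally chain connected, and the Picard number is constant in
smooth families of such varieties by~\cite[Theorem~1.1]{gj}. Hence this map is
bijective, and it matches the nef cones by~(i).
\end{proof}

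When the singular locus has positive dimension, one must first find a curve
that is not contained in it. In characteristic zero this can be done if the
index is large. For $s=-1$, the next statement is Wi\'sniewski's theorem.

\begin{theorem}\label{thm:index} Let $\X\to S$ be a family with
$\operatorname{char}k=0$. Suppose that $X$ has canonical singularities and that
$-K_X\sim rG$, where $G$ is an ample Cartier divisor on $X$ and $r$ is an
integer with $r\geq s+2$. Then an $\R$-line bundle on $\X$ is nef on $X$ if and
only if it is nef on $Y$.
\end{theorem}

\begin{proof} Suppose that $L$ is nef on $Y$ but not on $X$. Apply
Lemma~\ref{lem:threshold} with $B=K$ and $A=\epsilon L-K$, for small
$\epsilon>0$. By the rationality and basepoint-free
theorems~\cite[3.5 and 3.3]{km}, $\tau$ is rational and a multiple of $M$
defines a contraction $\phi\colon X\to Z$. It is not an isomorphism, because
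$M$ is not ample on $X$. It is birational, because $M^n$ can be computed on
$Y$, where it is positive. Let $m\geq1$ be the largest dimension of a fiber
of~$\phi$, and let $W$ be an $m$-dimensional component of a fiber.

I~claim that $m\geq r$. The argument is that of Fujita~\cite{fujita}. For
$1\leq j\leq r$, the divisor $-jG-K_X\sim(r-j)G$ is $\phi$-nef and $\phi$-big.
Relative Kawamata--Viehweg vanishing gives $R^m\phi_*\O_X(-jG)=0$. Since
$R^{m+1}\phi_*$ vanishes on all coherent sheaves, it follows that
$H^m(W,\O_W(-jG))=0$. By duality, $H^0(W,\omega_W(jG))=0$. Let
$\nu\colon W'\to W$ be a resolution. Then $\nu_*\omega_{W'}\subset\omega_W$,
and Kawamata--Viehweg vanishing on $W'$ gives
\[ \chi(W',K_{W'}+j\nu^*G)=h^0(W',K_{W'}+j\nu^*G)=0
\qquad\text{for }1\leq j\leq r. \]
The left side is a polynomial in $j$ of degree exactly $m$. This proves the
claim.

In particular $m>s$, so $W$ contains an integral curve that does not lie in
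$\Sing X$. This curve is $K$-negative and has $M$-degree zero.
Theorem~\ref{thm:bb}(ii) with $N=M$ produces an $M$-null curve. A minimal
$M$-null curve $C$ then satisfies $r\leq-K\cdot C\leq s+1$ by
Theorem~\ref{thm:length}, a contradiction.
\end{proof}

\subsection{Examples}\label{sub:ex}

For integers $a\geq b\geq1$, Totaro~\cite[Theorem~1.1]{totaro} constructs over
any field a degeneration of $\P^a\times\P^b$ with smooth total space. The
special fiber $X$ contains a copy of $\P^a$, whose normal bundle in the total
space is $\O(-1)^{\oplus b+1}$. There is a nef line bundle $M$ that contracts
exactly this $\P^a$, and is ample on the other fibers. The variety $X$ has
hypersurface singularities along a linear subspace of $\P^a$ of dimension
$s=a-b-1$, and for $a>b$ it is a terminal Fano variety. The minimal $M$-null
curves are lines in $\P^a$, and
\[ -K\cdot C=a-b=s+1,\qquad \dim\P^a=\frac{n+s+1}{2}. \]
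So the bound of Theorem~\ref{thm:length} is attained for every $s\geq-1$. For
$s\geq0$, it is attained in every dimension $n\geq s+3$ allowed by the parity
condition.

The same examples test the remaining hypotheses. For $a=b+1$, the variety $X$
has a single node, so the exception in Theorem~\ref{thm:isolated} occurs in
every odd dimension $n\geq3$. For $a=b+2$, the dimension is even and $X$ is
singular along a line, so the singularities in that theorem must be isolated.
They must also be complete intersections: \cite[Theorem~2.1]{totaro} gives a
Fano fourfold with one singular point, the quotient of a node by $\pm1$, whose
nef cone jumps. Finally, for $a=2b+1$ the anticanonical bundle of
$\P^a\times\P^b$ is divisible by $b+1$. Since the total space is smooth and $X$
is irreducible, the same holds on~$X$. Here $b+1=s+1$, so the bound on $r$ in
Theorem~\ref{thm:index} cannot be lowered.

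\begin{remark} The results above concern the nef cone only. They do not
construct extremal contractions in positive characteristic. Nor do they decide
whether the other Mori chambers of a smooth Fano variety are constant under
deformation: those chambers belong to birational models that are in general
neither smooth nor lci.
\end{remark}

\end{document}
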